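\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\de}{\partial}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\lap}{\triangle}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sW}{\mathscr{W}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{remark}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\title[A Liouville theorem for harmonic morphisms]{A local Liouville theorem for harmonic morphisms\\ of Euclidean spaces and groups of Heisenberg type}
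\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58E20, 53C43, 53C17, 35H20, 22E25}
\keywords{Harmonic morphism, Liouville theorem, sub-Laplacian, Carnot group, group of Heisenberg type}

\begin{document}
\begin{abstract}
We prove that, for $n\ge3$, every harmonic morphism from a connected open subset of $\R^m$ to $\R^n$ is the restriction of a polynomial map.
The same holds for harmonic morphisms from a connected open subset of a group of Heisenberg type to any Carnot group of dimension at least three.
As a consequence, no open subset of a round sphere has a nonconstant harmonic morphism to $\R^n$, $n\ge3$.
The proof shows that a germ of harmonic morphism is algebraic, by bounding orders of vanishing at a generic point, and then that it cannot branch.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A continuous map is a \emph{harmonic morphism} if its composition with every local harmonic function of the target is harmonic.
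Fuglede~\cite{Fu} and Ishihara~\cite{Is} characterized these maps in Riemannian geometry by a system of PDEs; the standard reference is~\cite{BW}.
For a map $\phi$ from an open set $\Omega\subset\R^m$ to $\R^n$, the system is
\begin{equation}\label{eq:system}
	\lap\phi_i=0,\qquad \langle\nabla\phi_i,\nabla\phi_j\rangle=\lambda^2\delta_{ij},
\end{equation}
where $\lambda$ is an unspecified function.
Nicolussi Golo, Pinamonti and Warhurst~\cite{NPW} have recently obtained the corresponding characterization for sub-Riemannian Lie groups.
Our aim is to find out which maps can solve these systems.

For $n\le2$ the local solutions of~\eqref{eq:system} depend on arbitrary functions.
For $n\ge3$ they are known when the fibres have dimension at most one.
If $m=n$, the nonconstant ones are similarities~\cite{Fu,Is}, and the case $m=n+1$ is part of Bryant's classification~\cite{Br}.
For arbitrary $m$, the closest result we know is the theorem of Ababou, Baird and Brossard~\cite{ABB}:
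\emph{if $n\ge3$ and $\Omega$ is the complement of a closed polar set in $\R^m$, then $\phi$ is a polynomial of degree at most $(m-2)/(n-2)$.}
This is a global statement about growth at infinity, and it gives no information on a map defined on a ball.

In the sub-Riemannian setting, Evseev~\cite{Ev} showed that nonconstant local harmonic morphisms of a Heisenberg group to itself are similarities.
Maps between Carnot groups with constant factor $\lambda$ are studied in~\cite{KNW}.

Our main result removes the global hypothesis from~\cite{ABB}, with no restriction on the fibres, and it applies to sub-Riemannian groups as well.
We write $Q_G$ for the homogeneous dimension of a Carnot group $G$, so that $Q_{\R^m}=m$.
Polynomials are taken in exponential coordinates.

\begin{thm}\label{thmA}
Let $G$ be a Euclidean space or a group of Heisenberg type, and let $H$ be a Carnot group of dimension at least $3$.
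Let $\Omega\subset G$ be open and connected.
Then every harmonic morphism $F:\Omega\to H$ is the restriction of a polynomial harmonic morphism $G\to H$.
If $F$ is not constant, its components in the $j$-th layer of $H$ have weighted degree at most $j\,(Q_G-2)/(Q_H-2)$.

In particular, for $n\ge3$, every nonconstant harmonic morphism from a connected open subset of $\R^m$ to $\R^n$ is a polynomial of degree at most $(m-2)/(n-2)$.
\end{thm}

Theorem~\ref{thmA} plays for harmonic morphisms the role that Liouville's theorem plays for conformal maps.
Every germ extends to the whole group, and the local classification is reduced to finitely many polynomial equations in finitely many unknowns.
The proof is completed in Section~\ref{sec:proofs}.

Our second result gives purely local obstructions to the existence of harmonic morphisms between the standard curved spaces.

\begin{thm}\label{thmB}
Let $M$ be a round sphere, or a complex or quaternionic projective space with its standard metric.
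Let $G$ be as in Theorem~\ref{thmA}.
\begin{enumerate}[label=(\roman*)]
\item Every harmonic morphism from a connected open subset of $M$ to $\R^n$, $n\ge3$, is constant.
\item Every harmonic morphism from a connected open subset of $M$ or of $G$ to the real hyperbolic space of dimension $n\ge4$ is constant.
\end{enumerate}
\end{thm}

For globally defined maps the source can be any Carnot group.
This is the easy part of the paper: its proof, in Section~\ref{sec:growth}, adapts the potential-theoretic idea of~\cite{ABB}.

\begin{thm}\label{thmC}
Let $G$ and $H$ be Carnot groups of dimension at least $3$.
Every harmonic morphism $G\to H$ is polynomial, with the degree bounds of Theorem~\ref{thmA}.
\end{thm}

The main work is to pass from a germ to a global map.
For each isotropic vector $\xi\in\C^n$, all powers of $\xi\cdot\phi$ are harmonic.
In Section~\ref{sec:alg} we study the ring generated by $\xi\cdot\phi$ and by the polynomials on $G$, with $\xi$ moving on a conic.
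If $\phi$ is transcendental, this ring contains functions whose order of vanishing is much larger than their degree.
We show that their leading forms single out a subgroup of the complexification of $G$ that does not depend on $\xi$.
Complex conjugation preserves the conic, so this subgroup is real, and this contradicts the positivity of the sub-Laplacian.
Hence $\phi$ is algebraic.
In Section~\ref{sec:branch} we show that an algebraic harmonic morphism has no real monodromy.
Both steps rely on the irreducibility of the isotropic cone, that is, on $n\ge3$.

Two ideas in Section~\ref{sec:alg} come from other subjects.
Proving algebraicity by bounding orders of vanishing is classical in transcendence theory; see Bost~\cite{Bo}.
Differentiating at a very general point, and following the base loci of sections of high multiplicity, is a technique of Ein, K\"uchle and Lazarsfeld~\cite{EKL}; see also Ambro and Ito~\cite{AI}.

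We do not prove Theorem~\ref{thmA} for an arbitrary Carnot group $G$.
This question is discussed in Section~\ref{sec:questions}, together with examples showing that the hypotheses and the degree bound are sharp.

\section{Carnot groups and harmonic morphisms}

\subsection{Carnot groups}\label{ss:carnot}
We identify a Carnot group $G$ with $\R^d$ by exponential coordinates adapted to the stratification.
A coordinate of the $j$-th layer has \emph{weight} $j$.
We denote by $\delta_\tau$ the dilations, by $\|\cdot\|$ a homogeneous norm, and by $\sP_N$ the space of complex polynomials of weighted degree at most $N$.
Left translations preserve $\sP_N$.

Let $X_1,\dots,X_r$ be an orthonormal basis of the first layer, seen as left-invariant vector fields.
We write $\nabla f=(X_1f,\dots,X_rf)$ and $\lap_G=\sum_aX_a^2$, and we abbreviate $L=\lap_G$.

We use the following standard facts; see~\cite[Chapter 5]{BLU}.
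The operator $L$ is hypoelliptic and satisfies the weak maximum principle.
A harmonic function on $G$ that is $O((1+\|p\|)^\kappa)$ is a polynomial of weighted degree at most $\kappa$.
If $d\ge3$, then $-L$ has a positive fundamental solution $\Gamma_G$, smooth away from the identity and homogeneous of degree $2-Q_G$.

\subsection{Groups of Heisenberg type}
Let $J_1,\dots,J_q$ be real skew-symmetric $r\times r$ matrices with $J_\alpha J_\beta+J_\beta J_\alpha=-2\delta_{\alpha\beta}I$.
Put $[x,x']=(\langle J_\alpha x,x'\rangle)_\alpha\in\R^q$.
The associated \emph{group of Heisenberg type} is $\R^r\times\R^q$ with the product
\[
	(x,t)(x',t')=\bigl(x+x',\,t+t'+\tfrac12[x,x']\bigr).
\]
\emph{From now on we allow $q=0$, so that Euclidean spaces are of Heisenberg type.}
With $T_\alpha=\de_{t_\alpha}$, the left- and right-invariant horizontal fields are
\begin{equation}\label{eq:fields}
	X_a=\de_{x_a}+\tfrac12\sum_\alpha(J_\alpha x)_aT_\alpha,
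	\qquad
	\hat X_a=\de_{x_a}-\tfrac12\sum_\alpha(J_\alpha x)_aT_\alpha .
\end{equation}
For $c\in\R^q\setminus\{0\}$, the matrix $J_c=\sum c_\alpha J_\alpha$ is invertible.
The forms $\theta_\alpha=\dd t_\alpha-\frac12\langle J_\alpha x,\dd x\rangle$ span the annihilator of the horizontal bundle.
For functions $c_\alpha$ we have
\begin{equation}\label{eq:levi}
	\dd\Bigl(\sum_\alpha c_\alpha\theta_\alpha\Bigr)(X_a,X_b)=-\langle J_ce_a,e_b\rangle .
\end{equation}
Harmonic functions on these groups are real analytic, because Kaplan's explicit fundamental solution~\cite{Ka} is real analytic away from the identity.

\subsection{Harmonic morphisms}
The following is contained in the main theorem and the appendix of~\cite{NPW}.

\begin{theorem}[\cite{NPW}]\label{thm:NPW}
Let $G$ and $H$ be sub-Riemannian Lie groups and $\Omega\subset G$ open.
A map $F:\Omega\to H$ is a harmonic morphism if and only if it is smooth and there is $\lambda:\Omega\to[0,+\infty)$ such that
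\begin{equation}\label{eq:NPW}
	\lap_G(v\circ F)=\lambda^2\,(\lap_Hv)\circ F\qquad\forall v\in C^\infty(H).
\end{equation}
In this case $F$ is a contact map, its horizontal differential vanishes where $\lambda=0$, and $F$ is a submersion where $\lambda\ne0$.
\end{theorem}

For $H=\R^n$, condition~\eqref{eq:NPW} is the system~\eqref{eq:system}, with $L$ in place of $\lap$ and with horizontal gradients.
In particular, $r\ge n$ if $\phi$ is not locally constant.
Let $\xi\in\C^n$ be \emph{isotropic}, that is, $\sum\xi_i^2=0$.
Then~\eqref{eq:system} gives
\begin{equation}\label{eq:powers}
	L\bigl((\xi\cdot\phi)^j\bigr)=0\qquad\forall j\in\N=\{0,1,2,\dots\}.
\end{equation}

For a Carnot group $H$ of rank $n$, the projection $\pi:H\to\R^n$ onto the first layer is a harmonic morphism with factor $1$.

\begin{lemma}\label{lem:lift}
Let $G$ and $H$ be Carnot groups, $\Omega\subset G$ open and connected, and $F:\Omega\to H$ a harmonic morphism.
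If $f=\pi\circ F$ is polynomial, then $F$ is the restriction of a polynomial harmonic morphism $G\to H$.
\end{lemma}
\begin{proof}
Let $F^{(j)}$ be the component of $F$ in the $j$-th layer.
The contact condition expresses $X_aF^{(j)}$ as a polynomial in $F^{(1)},\dots,F^{(j-1)}$ and $X_af$.
The coordinate vector fields of $G$ are combinations, with polynomial coefficients, of iterated brackets of the $X_a$.
By induction on $j$, all first partial derivatives of $F^{(j)}$ are polynomial, and thus so is $F^{(j)}$.

For polynomial $v$, equation~\eqref{eq:NPW} with $\lambda^2=|\nabla f_1|^2$ is a polynomial identity, so it holds on $G$.
It then holds for all smooth $v$, because it involves only the $2$-jet of $v$.
\end{proof}

\section{Polynomial multiples of harmonic functions}\label{sec:almansi}

In $\R^m$, a harmonic function times a polynomial of degree $N$ is polyharmonic of order $N+1$.
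We need a substitute for this fact in groups of Heisenberg type.
What matters is that the order of the annihilating operator grows \emph{linearly} in $N$.
Put $\lap_t=\sum_\alpha T_\alpha^2$ and
\[
	D_N=L\prod_{k=1}^N\bigl(L^2+4k^2\lap_t\bigr).
\]
This operator is left-invariant and homogeneous of weight $4N+2$.

\begin{proposition}\label{prop:almansi}
Let $G$ be of Heisenberg type, $P\in\sP_N$, and $h$ a harmonic function on an open subset of $G$.
Then $D_N(Ph)=0$.
\end{proposition}
\begin{proof}
Let $\sW$ be the algebra of differential operators on $G$ with polynomial coefficients.
We show that the operator $D_NP$ belongs to the left ideal $\sW L$.
If $q=0$, this holds because $\ad_L$ lowers the degree of the coefficients, so that $\ad_L^{N+1}P=0$.
Assume $q\ge1$.

The substitution $T_\alpha\mapsto i\tau_\alpha$, $t_\alpha\mapsto i\de_{\tau_\alpha}$ identifies $\sW$ with the polynomial differential operators in $(x,\tau)$.
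Put $\omega=|\tau|$, so that $\lap_t=-\omega^2$.
Let $\sW'\supset\sW$ be the algebra of differential operators on $\{\tau\neq0\}$ with coefficients in $\C[x,\tau,\omega^{-1}]$.
The matrix $J=\sum_\alpha J_\alpha T_\alpha$ satisfies $J^2=\omega^2I$.
Its entries, and $\omega$, commute with the $x_a$ and the $X_a$.
We regard $x$ and $X$ as column vectors of operators.
Then
\[
	[X_b,X_a]=J_{ab},\qquad [L,x]=2X,\qquad [L,X]=2JX .
\]
Let $\sN=\omega^{-1}L$ and $A=\ad_\sN$.
We get $Ax=2\omega^{-1}X$ and $A^2X=4X$.
Moreover, $Y:=x-J^{-1}X$ satisfies $AY=0$.

Next we compute $At_\alpha$.
By~\eqref{eq:fields},
\[
	[L,t_\alpha]=\sum_a(J_\alpha x)_aX_a=\sum_a(J_\alpha Y)_aX_a+\sum_{a,b}B_{ab}X_bX_a,
	\qquad B=J_\alpha J^{-1}=\omega^{-2}J_\alpha J .
\]
The symmetric part of $B$ is $-\omega^{-2}T_\alpha I$.
The skew-symmetric part contributes $\frac12\sum B_{ab}J_{ab}=-\frac12\tr(BJ)=-\frac12\tr J_\alpha=0$.
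So the last sum equals $-\omega^{-2}T_\alpha L$.
Since $[\omega^{-1},t_\alpha]=\omega^{-3}T_\alpha$, we obtain
\[
	At_\alpha=\omega^{-1}[L,t_\alpha]+\omega^{-3}T_\alpha L=\omega^{-1}\sum_a(J_\alpha Y)_aX_a .
\]
Therefore $A(A^2-4)$ annihilates all the coordinates $x_a$ and $t_\alpha$.

Each coordinate is thus a sum of eigenvectors of $A$ with eigenvalues $0,\pm2$.
Since $A$ is a derivation, $P=\sum_{|k|\le N}P_k$ with $(\sN-2k)P_k=P_k\sN$.
Hence $\prod_{|k|\le N}(\sN-2k)\,P\in\sW'L$.
Multiplying on the left by $\omega^{2N+1}$ gives $D_NP\in\sW'L$.

It remains to remove the denominators.
Each element of $\sW'$ is uniquely of the form $E_0+\omega E_1$, where $E_0$ and $E_1$ have coefficients in $\C[x,\tau,\omega^{-2}]$.
Keeping the first summand, we find that $\lap_t^jD_NP\in\sW L$ for some $j$.

We claim that $E\in\sW$ and $\lap_tE\in\sW L$ imply $E\in\sW L$.
Take principal symbols in the original variables $(x,t)$.
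The symbol of $L$ is monic in the variable dual to $x_1$, so it is coprime to the symbol of $\lap_t$.
Hence it divides the symbol of $E$.
Subtracting an element of $\sW L$ from $E$, we lower its order and keep the hypothesis.
The claim follows by induction, and it gives $D_NP\in\sW L$.
\end{proof}

\section{Algebraicity of harmonic morphisms}\label{sec:alg}

\begin{proposition}\label{prop:alg}
Let $G$ be of Heisenberg type, $\Omega\subset G$ open and connected, and $\phi:\Omega\to\R^n$ a harmonic morphism with $n\ge3$.
Then the components of $\phi$ are algebraic over the field of rational functions on $G$.
\end{proposition}

Any three components of $\phi$ form a harmonic morphism, so we assume $n=3$ throughout this section.

\subsection{A ring of leading forms}
For $s\in\C$, the vector $\xi(s)=(1-s^2,\,i(1+s^2),\,2s)$ is isotropic.
Put $u(p,s)=\xi(s)\cdot\phi(p)$.
Since $\phi$ is real,
\begin{equation}\label{eq:real}
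	s^2\,\overline{u(p,-1/\bar s)}=-u(p,s).
\end{equation}
For $N\ge1$, define
\[
	\sB_N=\operatorname{span}_\C\bigl\{P\,s^ku^j:\ P\in\sP_N,\ 0\le j\le N,\ 0\le k\le2(N-j)\bigr\}.
\]
The elements of $\sB_N$ are real analytic in $p$, and polynomial of degree at most $2N$ in $s$.

For $p\in\Omega$ and $M\in\N$, let $E_{N,M}(p)$ be the space of those $f\in\sB_N$ for which the Taylor series of $y\mapsto f(py,s)$ at $y=0$ has no terms of weight less than $M$.
This is the kernel of a linear map that depends smoothly on $p$.
So its dimension is locally constant on an open dense set.
By Baire's theorem, \emph{we can fix $p\in\Omega$ such that each $\dim E_{N,M}$ is constant near $p$}.

For $f\in E_{N,M}(p)$, let $f_M\in\C[s][y]$ be the part of weight $M$ of this Taylor series.
Define
\[
	\sA_{N,M}=\{f_M:f\in E_{N,M}(p)\},
	\qquad
	\sA_N=\bigoplus_{M\ge0}\sA_{N,M}\subset\C[s][y].
\]
By analyticity, $\bigcap_ME_{N,M}(p)=0$.
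Hence
\begin{equation}\label{eq:dim}
	\dim\sA_N=\dim\sB_N .
\end{equation}

\begin{lemma}\label{lem:ring}
The spaces $\sA_N$ have the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{it:ring} $\sP_N\subset\sA_N\subset\sA_{N+1}$ and $\sA_N\sA_{N'}\subset\sA_{N+N'}$.
\item\label{it:der} Right-invariant vector fields preserve $\sA_N$. The fields $X_a$ and the partial derivatives $\de_{y_k}$ map $\sA_N$ into $\sA_{N+1}$.
\item\label{it:kill} $D_N\sA_N=0$.
\item\label{it:conj} The map $f(y,s)\mapsto s^{2N}\overline{f(\bar y,-1/\bar s)}$ preserves $\sA_{N,M}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~\ref{it:ring} follows from the same inclusions for the spaces $\sB_N$.
Part~\ref{it:conj} follows from~\eqref{eq:real}.
By~\eqref{eq:powers} and Proposition~\ref{prop:almansi}, $D_N\sB_N=0$.
This gives~\ref{it:kill}, since $D_N$ is left-invariant and homogeneous.

To prove~\ref{it:der}, take $f\in E_{N,M}(p)$ with $M\ge1$, and put $p_\epsilon=p\cdot(\epsilon e_a,0)$.
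By the choice of $p$, there is a smooth family $f^\epsilon\in E_{N,M}(p_\epsilon)$ with $f^0=f$.
Let $\dot f\in\sB_N$ be its derivative at $\epsilon=0$.
The Taylor series of $y\mapsto f^\epsilon(p_\epsilon y)$ has no terms of weight less than $M$.
Neither has its derivative at $\epsilon=0$, which is
\[
	\dot f(py)+\hat X_a\bigl(f(p\,\cdot)\bigr)(y).
\]
Hence $\dot f\in E_{N,M-1}(p)$ and $\dot f_{M-1}=-\hat X_af_M$.
So the fields $\hat X_a$ preserve $\sA_N$, and so do their brackets, which span the $T_\alpha$.
The second assertion follows from~\eqref{eq:fields} and~\ref{it:ring}.
\end{proof}

\subsection{The base locus}
Let $\K$ be an algebraic closure of $\C(s)$.
The group law and the dilations $\delta_\tau$, $\tau\in\K$, make sense on $\K^d$, where $d=r+q$.
We denote by $\K\sA_N$ the $\K$-span of $\sA_N$ in $\K[y]$.
By Lemma~\ref{lem:ring}\ref{it:der}, it is invariant under left translations by elements of $\K^d$.

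For integers $R\ge1$, define
\[
	S_R=\bigl\{g\in\K^d:\ f(g)=0\text{ for all }f\in\sA_{N,M}\text{ with }M>RN\bigr\},
	\qquad S=\bigcup_RS_R .
\]
The sets $S_R$ are algebraic, dilation invariant and increasing in $R$.
Equivalently, $g\in S_R$ if and only if the polynomial $\tau\mapsto f(\delta_\tau g)$ has degree at most $RN$, for all $N$ and all $f\in\K\sA_N$.

For $g=(x,t)$ and $f\in\K[y]$, Taylor's formula reads
\[
	f(y\cdot\delta_\tau g)=\sum_j\tau^j\,(\sD_j(g)f)(y),
	\qquad
	\sD_j(g)=\sum_{k+2l=j}\frac{(x\cdot X)^k(t\cdot T)^l}{k!\,l!}.
\]
Here $\sD_j(g)$ is a combination of fixed operators that map $\sA_N$ into $\sA_{N+j}$, with coefficients that are polynomials of weight $j$ in $g$.
Since $\K\sA_N$ is invariant under left translations,
\begin{equation}\label{eq:taylor}
	f(y\cdot\delta_\tau g)=\sum_{j\le RN}\tau^j\,(\sD_j(g)f)(y)
	\qquad\forall f\in\K\sA_N,\ g\in S_R .
\end{equation}

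\begin{lemma}\label{lem:subgroup}
There are linear subspaces $S'\subset\K^r$ and $S''\subset\K^q$ with $[S',S']\subset S''$ and $S=S'\times S''$.
Moreover, $S=S_R$ for some $R$.
\end{lemma}
\begin{proof}
Let $g,g'\in S_R$ and $f\in\K\sA_N$.
By~\eqref{eq:taylor},
\[
	f(\delta_\tau(gg'))=\sum_{j\le RN}\tau^j\,(\sD_j(g')f)(\delta_\tau g).
\]
Each $\sD_j(g')f$ in this sum lies in $\K\sA_{(R+1)N}$.
So the degree in $\tau$ is at most $RN+R(R+1)N$, and $S$ is closed under products.

If $(x,t)\in S$, then $(0,2t)=(x,t)\cdot\delta_{-1}(x,t)\in S$.
Using dilations and products, we get $(0,ct)\in S$ and $(cx,0)\in S$ for all $c\in\K$.
The first assertion now follows from the group law.
The second holds because a finite-dimensional vector space over an uncountable field is not a countable union of proper algebraic subsets.
\end{proof}

The subspaces $S'$ and $S''$ could a priori move with $s$.
The next lemma shows that they do not, because the degree in $s$ of the elements of $\sA_N$ is only linear in $N$.

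\begin{lemma}\label{lem:realS}
The subspaces $S'$ and $S''$ are spanned by real vectors.
\end{lemma}
\begin{proof}
The derivation $\de_s$ extends to $\K$, and we let it act on the coefficients of polynomials in $\K[y]$.
Fix $g\in S_R$.
We claim that
\begin{equation}\label{eq:ds}
	(\de_s^jf)(g)=0\qquad\text{whenever }f\in\sA_{N,M}\text{ and }M>R(N+j)+2j .
\end{equation}
For $j=0$ this is the definition of $S_R$.
Assume~\eqref{eq:ds} for $j$, and let $M>R(N+j+1)+2(j+1)$.
Differentiating the identity $(\de_s^jf)(g)=0$ in $\K$ gives
\[
	(\de_s^{j+1}f)(g)=-\sum_{k=1}^d(\de_sg_k)\,(\de_s^j\de_{y_k}f)(g).
\]
Now $\de_{y_k}f$ lies in $\sA_{N+1}$ and is homogeneous of weight at least $M-2>R(N+1+j)+2j$.
So the right-hand side vanishes, and~\eqref{eq:ds} is proved.

Write $f\in\sA_{N,M}$ as $\sum_{k\le2N}s^kf^{[k]}$, with $f^{[k]}\in\C[y]$.
Each $f^{[k]}$ is a $\C[s]$-linear combination of the $\de_s^jf$ with $j\le2N$.
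By~\eqref{eq:ds}, all the $f^{[k]}$ vanish at $g$ as soon as $M>(3R+4)N$.

Let $\tilde S_R\subset\K^d$ be the common zero set of the $f^{[k]}$, for all $f\in\sA_{N,M}$ with $M>RN$.
We have shown that $\tilde S_R\subset S_R\subset\tilde S_{3R+4}$, so $S=\bigcup_R\tilde S_R$.
By Lemma~\ref{lem:ring}\ref{it:conj}, the family of polynomials defining $\tilde S_R$ is closed under complex conjugation.
Thus $\tilde S_R$ is defined by real polynomials, and $S$ is invariant under $\operatorname{Aut}(\K/\R)$.

The fixed field of this group is $\R$.
Indeed, complex conjugation extends to $\K$, and for each $\kappa\in\K\setminus\C$ there is a $\C$-automorphism of $\K$ sending $\kappa$ to $\kappa+1$.
The bases of $S'$ and $S''$ in reduced echelon form are unique.
So they are fixed by $\operatorname{Aut}(\K/\R)$, and hence they are real.
\end{proof}

\begin{lemma}\label{lem:all}
$S=\K^d$.
\end{lemma}
\begin{proof}
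Suppose not.
Then $S'\neq\K^r$, because $[\K^r,\K^r]$ spans $\K^q$.
By Lemma~\ref{lem:realS}, there is a nonzero \emph{real} linear form $\ell(x)$ that vanishes on $S'$.
We have $D_N\ell^M=\lap_x^{2N+1}\ell^M$, where $\lap_x=\sum_a\de_{x_a}^2$.
Since $|\ell|^2>0$, this is not zero for $M\ge4N+2$.
By Lemma~\ref{lem:ring}\ref{it:kill},
\begin{equation}\label{eq:zero}
	\ell^M\in\K\sA_N\quad\Longrightarrow\quad M<4N+2 .
\end{equation}
We will contradict~\eqref{eq:zero}.

Fix $R$ with $S=S_R$.
Choose projections $\pi':\K^r\to S'$ and $\pi'':\K^q\to S''$, and put $W=\ker\pi'\times\ker\pi''$.
For $y=(x,t)$, define
\[
	v(y)=\bigl(-\pi'x,\ -\pi''(t-\tfrac12[x,\pi'x])\bigr)\in S .
\]
The map $v$ is polynomial and commutes with dilations.
It satisfies $y\cdot v(y)\in W$ and $\ell(y\cdot v(y))=\ell(y)$.
Apply~\eqref{eq:taylor} with $g=v(y)$ and $\tau=1$.
Together with Lemma~\ref{lem:ring}\ref{it:ring}, this shows that for $f\in\K\sA_N$ the polynomial $y\mapsto f(y\cdot v(y))$ belongs to $\K\sA_{(2R+1)N}$.
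In particular,
\begin{equation}\label{eq:flat}
	f\in\K\sA_N\ \text{ and }\ f|_W=\ell^M|_W\quad\Longrightarrow\quad\ell^M\in\K\sA_{(2R+1)N}.
\end{equation}

Put $R'=8(2R+1)$.
Then $S_{R'}\cap W=S\cap W=\{0\}$.
So there are finitely many $f_i\in\sA_{N_i,M_i}$, with $M_i>R'N_i$, that have no common zero in $W\setminus\{0\}$.
By the Nullstellensatz, their restrictions generate an ideal of finite codimension in the graded ring $\K[W]$.
By the graded Nakayama lemma, there is $e\ge1$ such that the monomials of weight at most $e$ generate $\K[W]$ as a module over the subring generated by the $f_i|_W$.

Hence, for every $M$, the function $\ell^M|_W$ is a $\K$-linear combination of restrictions of products $b\prod_if_i^{k_i}$, where $b$ is a monomial of weight at most $e$ and $\sum k_iM_i\le M$.
For these products $\sum k_iN_i\le M/R'$, so they belong to $\sA_N$ with $N=e+\lfloor M/R'\rfloor$.
By~\eqref{eq:flat} and~\eqref{eq:zero},
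\[
	M<4(2R+1)(e+M/R')+2=\tfrac12M+4(2R+1)e+2 .
\]
This is false for large $M$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:alg}}
By Lemmas~\ref{lem:subgroup} and~\ref{lem:all}, there is $R$ such that $\sA_{N,M}=0$ whenever $M>RN$.
By~\eqref{eq:dim},
\[
	\dim\sB_N\le(2N+1)\dim\sP_{RN}=O(N^{d+1}).
\]
On the other hand, let $P$ range over the monomials in $\sP_N$.
Then the list of generators $Ps^ku^j$ of $\sB_N$ has $(N+1)^2\dim\sP_N\ge cN^{d+2}$ entries, for some $c>0$.
For large $N$ they are linearly dependent.

So there is a nonzero polynomial $\Psi$ with $\Psi(\cdot,s,u(\cdot,s))\equiv0$.
It follows that $u(\cdot,s)$ is algebraic for all but finitely many $s\in\C$.
For any three distinct values of $s$, the vectors $\xi(s)$ form a basis of $\C^3$.
Thus $\phi_1,\phi_2,\phi_3$ are algebraic.
\qed

\section{Absence of branching}\label{sec:branch}

\begin{proposition}\label{prop:branch}
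Let $G$, $\Omega$ and $\phi$ be as in Proposition~\ref{prop:alg}, with $\phi$ not constant.
Then there are a real algebraic set $Z\subset G$ of dimension at most $d-2$ and a harmonic morphism $G\setminus Z\to\R^n$ that agrees with $\phi$ on a nonempty open set.
\end{proposition}

We complexify $G=\R^d$ to $\C^d$.
Let $\sigma(\mu,\nu)=\sum_a\mu(X_a)\nu(X_a)$ be the bilinear form on covectors given by the symbol of $L$.
A complex hypersurface is \emph{characteristic} if $\sigma(\nu,\nu)=0$ for each conormal $\nu$ at each smooth point.
Recall that $r\ge n\ge3$.

\subsection{The singular hypersurface}
Let $\Theta$ be the product of the leading coefficients and the discriminants of the minimal polynomials of the $\phi_i$.
Fix a germ of $\phi$ at a point of $\Omega$ where $\Theta\ne0$.
It continues holomorphically along every path in $\{\Theta\neq0\}\subset\C^d$.
We call its continuations \emph{branches}.
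There are finitely many branches at each point, they satisfy~\eqref{eq:powers}, and their products with $\Theta$ are bounded over bounded sets.

We will use the following consequence twice.
Suppose that, in a polydisc with holomorphic coordinates, a branch continues along all paths that avoid $\{z_1\cdots z_l=0\}$.
Then it has a convergent expansion in powers of $z_1^{1/k},\dots,z_l^{1/k}$, for some $k$, with exponents bounded below and with coefficients holomorphic in the remaining variables.

\begin{lemma}\label{lem:sigma}
There is a characteristic algebraic hypersurface $\Sigma\subset\C^d$, possibly empty, such that the branches continue along every path in $\C^d\setminus\Sigma$.
The set $Z=\Sigma\cap\R^d$ has dimension at most $d-2$.
\end{lemma}
\begin{proof}
Let $\Sigma$ be the union of the irreducible components of $\{\Theta=0\}$ that contain a smooth point of $\{\Theta=0\}$ at which some branch does not extend holomorphically.
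The singular locus of $\{\Theta=0\}$ has complex codimension at least $2$, so its complement in a ball is simply connected.
By Hartogs' theorem, the branches continue along all paths in $\C^d\setminus\Sigma$.

At a smooth point as above, choose coordinates $(z,w)$ with $\{\Theta=0\}=\{z=0\}$.
Some component $f$ of some branch has an expansion $\sum_\gamma c_\gamma(w)z^\gamma$ in which an exponent $\gamma\notin\N$ occurs.
Take the least such $\gamma$.
The coefficient of $z^{\gamma-2}$ in $Lf=0$ is $\gamma(\gamma-1)\,c_\gamma\,\sigma(\dd z,\dd z)|_{z=0}$.
Hence $\sigma(\dd z,\dd z)=0$ on $\{z=0\}$, and the whole irreducible component is characteristic.

If $Z$ contained a real-analytic hypersurface, its real conormal $\nu$ would satisfy $\sum_a\nu(X_a)^2=0$.
All the $X_a$ would be tangent to it, although they are bracket generating.
\end{proof}

Remove from $Z$ an algebraic subset of dimension at most $d-3$, so that the rest is a real-analytic submanifold of dimension $d-2$, possibly empty.
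Let $Z'$ be a connected component of this submanifold.

\begin{lemma}\label{lem:coords}
There are a point of $Z'$ and holomorphic coordinates $(z_1,z_2,w)$ centred at it such that, near this point:
\begin{enumerate}[label=(\alph*)]
\item\label{it:c1} the real points are given by $z_2=\bar z_1$ and $w\in\R^{d-2}$, and $Z'$ is the set of real points with $z_1=0$;
\item\label{it:c2} $\sigma(\dd z_1,\dd z_1)=\sigma(\dd z_2,\dd z_2)=0$ and $\sigma(\dd z_1,\dd z_2)\ne0$;
\item\label{it:c3} $\Sigma\subset\{z_1z_2=0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that $\sigma$ is positive definite on the real conormal plane at some point of $Z'$.
Otherwise, along an open piece of $Z'$ there is a smooth nowhere zero form $\theta=\sum c_\alpha\theta_\alpha$ that annihilates $TZ'$.
Then $\dd\theta$ vanishes on $TZ'$.
Since one conormal direction annihilates the horizontal space, $TZ'$ meets that space in dimension at least $r-1$.
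By~\eqref{eq:levi}, this intersection is isotropic for the nondegenerate form $\langle J_c\cdot,\cdot\rangle$.
So $r-1\le r/2$, which contradicts $r\ge3$.

Near such a point, choose real-analytic coordinates $(v_1,v_2,w)$ with $Z'=\{v=0\}$ and $\sigma(\dd v_j,\dd v_k)=\delta_{jk}$ along $Z'$.
The equation $\sigma(\dd z_1,\dd z_1)=0$ can be solved for $\de_{v_2}z_1$ near $\dd z_1=\dd v_1+i\,\dd v_2$.
By the Cauchy--Kovalevskaya theorem, it has a solution with this differential at the point and with $z_1=v_1$ on $\{v_2=0\}$.
Let $z_2$ be the holomorphic extension of $\bar z_1$ from the real points.
Then~\ref{it:c1} and~\ref{it:c2} hold, and they persist if we move the point slightly in $Z'$.

For~\ref{it:c3}, take a reduced local equation $\rho$ of $\Sigma$, and divide it by $z_2$ if $z_2$ is a factor.
Write $\rho(z_1,0,w)=z_1^l\,c(z_1,w)$ with $c(0,w)\not\equiv0$.
Moving the point in $Z'$, we may assume that $c(0,0)\neq0$.
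If $l=0$ we are done.
Otherwise $\rho$ is a unit times a Weierstrass polynomial in $z_1$, which reduces to $z_1^l$ on $\{z_2=0\}$.
Moving the point again, we may assume that the discriminant of this polynomial is a unit times a power of $z_2$.
Its roots are then holomorphic functions $g$ of $(z_2^{1/k},w)$, for some $k$, that vanish for $z_2=0$.

Suppose that one of the roots is not identically zero, say $g=a(w)z_2^\gamma+\dots$ with $\gamma>0$ and $a\not\equiv0$.
The graph $z_1=g$ is characteristic, so $2\sigma(\dd z_1,\dd g)=\sigma(\dd g,\dd g)$ on it.
By~\ref{it:c2}, the left-hand side has order exactly $\gamma-1$ in $z_2$, while the right-hand side has order at least $2\gamma-1$.
This contradiction proves~\ref{it:c3}.
\end{proof}

\subsection{Expansions at a crossing}
In the coordinates of Lemma~\ref{lem:coords}, consider convergent series
\[
	f=\sum c_{\beta\gamma}(w)\,z_1^\beta z_2^\gamma,
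	\qquad\beta,\gamma\in\tfrac1k\mathbb Z\text{ bounded below}.
\]
The \emph{degree} of a term is $\beta+\gamma$.
Split $f=f_{00}+f_{10}+f_{01}+f_{11}$, where the first index is $1$ for the terms with $\beta\notin\N$, and the second index is $1$ for the terms with $\gamma\notin\N$.

\begin{lemma}\label{lem:oneside}
If $Lf=L(f^2)=0$, then $f_{11}=0$, and either $f_{10}=0$ or $f_{01}=0$.
\end{lemma}
\begin{proof}
The operator $L$ has holomorphic coefficients.
So it preserves the series with all $\beta\in\N$, and also those with all $\gamma\in\N$.
By Lemma~\ref{lem:coords}\ref{it:c2}, it is the sum of $m(w)\de_{z_1}\de_{z_2}$, where $m\neq0$, and of terms that lower the degree by at most one.

Let $c\,z_1^\beta z_2^\gamma$ be a nonzero term of least degree in $f_{11}$.
The coefficient of $z_1^{\beta-1}z_2^{\gamma-1}$ in $Lf$ is $m\beta\gamma c\ne0$, which is impossible.
Thus $f_{11}=0$, and likewise $(f^2)_{11}=0$.

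The same computation, applied to a term of least degree in $f_{10}$, gives $\gamma=0$.
So, if $f_{10}\neq0$, its part of least degree is a single term $a(w)z_1^\beta$ with $\beta\notin\N$.
Similarly, if $f_{01}\neq0$, its part of least degree is $b(w)z_2^\gamma$ with $\gamma\notin\N$.
If both were nonzero, then $(f^2)_{11}=2(f_{10}f_{01})_{11}$ would contain the nonzero term $2ab\,z_1^\beta z_2^\gamma$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:branch}}
The set $G\setminus Z$ is connected, and $\phi$ continues along every path in it.
These continuations are real-valued and satisfy~\eqref{eq:system}.
We must show that they are single-valued.
By general position, $\pi_1(G\setminus Z)$ is generated by the conjugates of small loops around the components $Z'$, one loop for each component.
So it suffices to show that each real continuation, still called $\phi$, extends holomorphically across the point given by Lemma~\ref{lem:coords}.

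By Lemma~\ref{lem:coords}\ref{it:c3}, $\phi$ is given near this point by a series as above, with coefficients $c_{\beta\gamma}$ valued in $\C^n$.
Choose the roots $z_1^{1/k}$ and $z_2^{1/k}$ to be complex conjugate on real points.
Since $\phi$ is real, $c_{\gamma\beta}(w)=\overline{c_{\beta\gamma}(w)}$ for real $w$.
Hence $\phi_{10}=0$ if and only if $\phi_{01}=0$.

Apply Lemma~\ref{lem:oneside} to $f=\xi\cdot\phi$, with $\xi$ isotropic.
Isotropic vectors span $\C^n$, so $\phi_{11}=0$.
Moreover, the isotropic cone is contained in the union of the two linear subspaces
\[
	\{\xi:\xi\cdot\phi_{10}=0\}\qquad\text{and}\qquad\{\xi:\xi\cdot\phi_{01}=0\}.
\]
Since $n\ge3$, the cone is irreducible.
It therefore lies in one of these subspaces, which must be all of $\C^n$.
Thus $\phi_{10}=\phi_{01}=0$, and $\phi=\phi_{00}$ is holomorphic.
\qed

\section{Growth of harmonic morphisms}\label{sec:growth}

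In this section $G$ is any Carnot group of dimension $d\ge3$, and $Z\subset G$ is either empty or a real algebraic set of dimension at most $d-2$.

\subsection{Removable sets}

\begin{lemma}\label{lem:remove}
Let $v\in C^\infty(G\setminus Z)$ be bounded on bounded sets, with $Lv\le0$.
Then $Lv\le0$ on $G$ in the sense of distributions.
\end{lemma}
\begin{proof}
Let $0\le\eta\in C_c^\infty(G)$.
We may assume that $0\le v\le1$ on the support of $\eta$.
The set $Z$ has locally finite Euclidean $(d-2)$-dimensional Hausdorff measure, so it has zero $2$-capacity~\cite[Section 4.7]{EG}.
Hence there are smooth $\chi_k:G\to[0,1]$, vanishing near $Z\cap\operatorname{supp}\eta$, such that $\chi_k\to1$ almost everywhere and $\nabla\chi_k\to0$ in $L^2(\operatorname{supp}\eta)$.

Testing $Lv\le0$ with $(1-v)\eta^2\chi_k^2$ gives $\int\eta^2\chi_k^2|\nabla v|^2\le4\int|\nabla(\eta\chi_k)|^2$.
So $\eta\nabla v\in L^2$.
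Testing with $\eta\chi_k$ gives
\[
	0\ge\int\chi_k\,v\,L\eta+\int v\,\langle\nabla\chi_k,\nabla\eta\rangle-\int\eta\,\langle\nabla\chi_k,\nabla v\rangle .
\]
Letting $k\to\infty$, we get $\int vL\eta\le0$.
\end{proof}

\subsection{Comparison of fundamental solutions}

\begin{lemma}\label{lem:growth}
Let $H$ be a Carnot group of dimension at least $3$, and let $F:G\setminus Z\to H$ be a harmonic morphism.
Then there is $C$ such that
\[
	\|F(p)\|\le C\,(1+\|p\|)^{(Q_G-2)/(Q_H-2)}\qquad\forall p\in G\setminus Z.
\]
\end{lemma}
\begin{proof}
Let $\vartheta:(0,\infty)\to(0,1]$ be smooth and concave, with $\vartheta(\tau)=\tau$ for small $\tau$ and $\vartheta(\tau)=1$ for large $\tau$.
Then $\vartheta\circ\Gamma_H$ extends smoothly to $H$, and $\lap_H(\vartheta\circ\Gamma_H)\le0$.
By~\eqref{eq:NPW} and Lemma~\ref{lem:remove}, the positive function $v=\vartheta\circ\Gamma_H\circ F$ satisfies $Lv\le0$ on $G$ in the sense of distributions.
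For standard mollifiers $\rho_\epsilon$, the functions $v_\epsilon(p)=\int\rho_\epsilon(g)v(gp)\,\dd g$ are smooth and positive, and $Lv_\epsilon\le0$.

Fix $p_0\notin Z$ and a small closed ball $B$ around $p_0$ that does not meet $Z$.
On $B$, the functions $v_\epsilon$ converge uniformly to $v>0$.
By the maximum principle, $v_\epsilon\ge c\,\Gamma_G(p_0^{-1}\,\cdot)$ outside $B$ for small $\epsilon$, with $c>0$ independent of $\epsilon$.
Letting $\epsilon\to0$, we obtain
\[
	c'\,(1+\|p\|)^{2-Q_G}\le v(p)\le C'\,(1+\|F(p)\|)^{2-Q_H}\qquad\forall p\in G\setminus Z,
\]
which proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC}}
Apply Lemma~\ref{lem:growth} with $Z=\emptyset$.
The components of $\pi\circ F$ are harmonic and have polynomial growth, so they are polynomials.
By Lemma~\ref{lem:lift}, $F$ is polynomial.
Its $j$-th layer component is $O(\|F\|^j)$, so Lemma~\ref{lem:growth} gives the degree bounds.
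\qed

\section{Proofs of Theorems~\ref{thmA} and~\ref{thmB}}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thmA}}
We may assume that $F$ is not constant.
Then $\lambda\not\equiv0$, so $F$ is a submersion somewhere and $\dim G\ge3$.
Let $n$ be the rank of $H$ and put $\phi=\pi\circ F:\Omega\to\R^n$.
This is a nonconstant real-analytic harmonic morphism.
By Lemma~\ref{lem:lift} and Theorem~\ref{thmC}, it is enough to show that $\phi$ is polynomial.

\emph{Case $n\ge3$.}
By Proposition~\ref{prop:branch}, $\phi$ agrees on an open set with a harmonic morphism $\tilde\phi:G\setminus Z\to\R^n$.
By Lemma~\ref{lem:growth}, $\tilde\phi$ is bounded on bounded sets and has polynomial growth.
Lemma~\ref{lem:remove}, applied to $\pm\tilde\phi_i$, and hypoellipticity show that each $\tilde\phi_i$ extends to a harmonic function on $G$.
Hence $\tilde\phi$ is polynomial.
Since $\Omega$ is connected and $\phi$ is analytic, $\phi$ equals this polynomial on $\Omega$.

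\emph{Case $n=2$.}
Here $H$ is not abelian, and its second layer has dimension one.
The pull-back by $F$ of the corresponding contact form annihilates the horizontal bundle, so it equals $\sum c_\alpha\theta_\alpha$ for some functions $c_\alpha$.
Its differential is $-\dd\phi_1\wedge\dd\phi_2$.

Restrict to a connected open set where $\lambda\neq0$.
On horizontal vectors, $\dd\phi_1\wedge\dd\phi_2$ has rank $2$, while by~\eqref{eq:levi} it has rank $0$ or $r$.
So $r=2$, $q=1$, and $G$ is the first Heisenberg group.
This case is due to Evseev~\cite{Ev}, and we include a short argument.

Put $f=\phi_1+i\phi_2$.
By~\eqref{eq:system}, $(X_1\pm iX_2)f=0$ for one choice of sign.
Together with $Lf=0$, this gives $T_1f=0$.
So $f$ is a holomorphic or antiholomorphic function of $x_1+ix_2$, and $|c_1|=|f'|^2$.
In the identity
\[
	-\dd\phi_1\wedge\dd\phi_2=\dd c_1\wedge\theta_1+c_1\,\dd\theta_1 ,
\]
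the left-hand side and $\dd\theta_1$ are multiples of $\dd x_1\wedge\dd x_2$.
Hence $\dd c_1\wedge\theta_1=0$, so $X_1c_1=X_2c_1=0$ and $c_1$ is constant.
Thus $f$ is affine on an open set, and by analyticity on $\Omega$.
\qed

\subsection{Proof of Theorem~\ref{thmB}}
The radial projection $\R^k\setminus\{0\}\to S^{k-1}$ and the Hopf fibrations are harmonic morphisms~\cite{BW}.
So a nonconstant harmonic morphism on a connected open subset of $M$ lifts to a nonconstant one on a connected open cone in some $\R^k$.
The lift is invariant under positive dilations.

(i) By Theorem~\ref{thmA}, the lift is a polynomial.
Being homogeneous of degree zero, it is constant.

(ii) It suffices to treat a source $\Omega\subset G$.
Use the upper half-space model, and write $F=(y,\eta)$ with $y\in\R^{n-1}$ and $\eta>0$.
Suppose that $F$ is not constant.
By Theorem~\ref{thm:NPW} it is a submersion somewhere, so $y_1$ and $y_2$ are not constant.

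The projection of hyperbolic space onto $\R^{n-1}$ is a harmonic morphism, and inversions centred on the boundary are isometries.
Since $n-1\ge3$, Theorem~\ref{thmA} shows that $y$ is polynomial.
It also shows that
\[
	\frac{y_1}{|y|^2+\eta^2-2by_2+b^2}
\]
is polynomial for every $b\in\R$.
So $|y|^2+\eta^2=P_1/P_2$ with coprime polynomials $P_1,P_2$.
For each $b$, the polynomial $E_b=P_1-2bP_2y_2+b^2P_2$ is coprime to $P_2$ and divides $P_2y_1$.
Hence it divides $y_1$.

Up to scalars, $y_1$ has finitely many divisors.
So three of the $E_b$ are constant multiples of a single polynomial.
Then so are $P_2y_2$ and $P_2$, and $y_2$ is constant.
This is a contradiction.
\qed

\section{Examples and questions}\label{sec:questions}

\subsection{Sharpness}
The degree bound of Theorem~\ref{thmA} is attained by the quadratic Hopf map $\R^4\to\R^3$.
It is also attained on the second Heisenberg group $\C^2\times\R$, where $Q_G=6$.
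Indeed, let $A_1,A_2,A_3$ be the Pauli matrices and consider
\[
	\phi(x,t)=\bigl(\tfrac14\langle A_1x,x\rangle,\ \tfrac14\langle A_2x,x\rangle,\ \tfrac14\langle A_3x,x\rangle,\ t\bigr)\in\R^4 .
\]
Its components are harmonic of weighted degree $2$.
Their horizontal gradients $\frac12A_jx$ and $\frac12ix$ are orthogonal and have the same length.

The hypothesis $\dim H\ge3$ is necessary, as holomorphic functions show.
The positivity of the metric is necessary as well.
On the Minkowski space $\R^{1,1}\times\R^n$, the map $(x_0,x_1,y)\mapsto y+h(x_0-x_1)$ solves~\eqref{eq:system} for every smooth $h:\R\to\R^n$.

\subsection{Two questions}
Theorem~\ref{thmC} holds for every Carnot source.
The main obstacle to the same generality in Theorem~\ref{thmA} is Proposition~\ref{prop:almansi}.
Its proof uses that the symbol of $J$ has a single pair of eigenvalues, and Lemma~\ref{lem:all} needs the resulting linear bound on the order of $D_N$.

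\begin{question}
Does Theorem~\ref{thmA} hold for every Carnot group $G$?
\end{question}

The proof of Theorem~\ref{thmB}(ii) loses one dimension in projecting to the boundary.

\begin{question}
Is there a nonconstant harmonic morphism from a connected open subset of some $\R^m$ to hyperbolic $3$-space?
\end{question}

\end{document}
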